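# Strong approximation and discrepancy for empirical processes of independent and mixing observations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how closely an empirical process indexed by an arbitrary bounded class of Vapnik–Chervonenkis type can be coupled with a Gaussian process. For the least favourable law of the observations, the error is the combinatorial discrepancy of the class. In particular, covering numbers of order $\varepsilon^{-\nu}$, $\nu>2$, give the rate $n^{-1/\nu}$ for every law, and this exponent is optimal. The upper bounds also hold for non-stationary random fields under mixing and variance conditions.

## 1. Introduction

Uniform inference on a distribution, a density or a regression function usually rests on replacing an empirical process by a Gaussian one. For observations $X_1,\dots,X_n$ and a class $\mathcal F$ of functions bounded by one, the empirical process is $n^{-1/2}\sum_i(f(X_i)-Ef(X_i))$, $f\in\mathcal F$. A *strong approximation* at rate $\varepsilon_n$ is a Gaussian process with the same covariance, defined on the same probability space, that is uniformly within $O(\varepsilon_n)$ of it with high probability. For indicators of half-lines, Komlós, Major and Tusnády [16] obtained the optimal rate $n^{-1/2}\log n$. In the rest of this section, logarithmic factors are omitted.

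A central problem is to find the optimal rate for other classes. Two approaches have been used for independent observations.

The first extends the dyadic construction of [16]. Massart [20], Rio [27] and Koltchinskii [15] obtained $n^{-1/(2p)}$ for regular classes and regular laws on $\mathbb R^p$. Beck [3] showed by methods of discrepancy theory that this exponent is optimal for balls. Cattaneo and Yu [9] obtained $n^{-1/\max(p,2)}$ for suitable Lipschitz classes. These results use the geometry of the sample space.

The second approach, due to Dudley and Philipp [10], couples a finite-dimensional marginal and works for every law. For classes with uniform covering numbers of order $\varepsilon^{-\nu}$, Berthet and Mason [5] obtained in this way the rate $n^{-1/(2+5\nu)}$. To our knowledge, neither the optimal exponent for such classes nor the quantity that governs the rate for a given class has been identified.

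The same problem arises for sums of a random field over a class of sets. Rio [26] treated independent fields. For mixing fields, Berkes and Morrow [4] approximated sums over boxes of volume $n$ by a Brownian sheet with error $n^{1/2-\varepsilon}$, for a small $\varepsilon>0$. See Bonnerjee and Karmakar [7] for recent work on dependent fields.

We show that the optimal distribution-free rate is $n^{-1/2}$ times the discrepancy of the class. The proof loosely resembles the way in which Lenart [17, proof of Theorem 3.1] handles spectral estimators of almost periodically correlated series. He separates the Gaussian pairings from a fourth-order cumulant remainder, bounds the remainder by mixing uniformly in the location of the sample, and lets smoothing make it negligible. Stationarity is not needed. We bound cumulant-type terms of order $\log n$ separately in each spectral band of the covariance matrix.

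Several tools come from earlier work. Expansions under weak dependence follow Tikhomirov [29], Barbour [2], and Liu and Austern [18]. Bounding a coupling error by the velocity of a Gaussian interpolation is the method of Bonis [6] and of Fang and Koike [12]; see [11] for related bounds in the Euclidean norm. The passage from determinants to factorizations adapts an argument of Matoušek, Nikolov and Talwar [23]. The main new step is the choice of the velocity. In each term of the expansion, mass is moved along the factor that lies in the lowest spectral band.

Section 2 sets out the assumptions. Section 3 gives the upper bounds and Section 4 the matching lower bound. Section 5 treats random fields and kernel density estimators. The proofs are collected in the Appendix.

## 2. Definitions and assumptions

Let $T\subset\mathbb Z^d$ have $n\ge2$ sites, with distances measured in the maximum norm. At each site $v$ we observe $(X_v,Y_v)$, where $X_v$ takes values in a Polish space $\mathcal X$ and $|Y_v|\le1$. For a bounded measurable function $f$, put
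$$S(f)=\sum_{v\in T}\bigl(Y_vf(X_v)-E[Y_vf(X_v)]\bigr).$$
The choice $Y_v\equiv1$ gives the unnormalized empirical process. The choice $X_v=v$ gives weighted and set-indexed sums of the field $Y$.

We write $G$ for a centred Gaussian process with the covariance of $S$. A *coupling* is a construction of $G$ on an extension of the underlying probability space. Throughout, $\mathcal F$ is a finite or countable class of measurable functions with values in $[-1,1]$.

**Definition 2.1.** For $I\subset T$, let $\mathcal A_I$ be the $\sigma$-algebra generated by the observations in $I$. Put
$$\alpha(I,J)=\sup\{|P(A\cap B)-P(A)P(B)|:A\in\mathcal A_I,\ B\in\mathcal A_J\}.$$
Let $\beta(I,J)\ge\alpha(I,J)$ be the total variation distance between the joint law of the two groups of observations and the product of their laws.

Our dependence condition is the following.

**(A1)** *There are $a>0$ and $c_0\ge1$ such that, for disjoint non-empty $I,J\subset T$,*
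$$\alpha(I,J)\le c_0(|I|+|J|)^{c_0}\exp\{-\operatorname{dist}(I,J)^a/c_0\}.$$

We write **(A1′)** for the same condition with $\beta$ in place of $\alpha$. We also exclude almost complete cancellation between the summands.

**(A2)** *There is $\kappa\ge1$ such that, for every bounded measurable $f$,*
$$\sum_{v\in T}\operatorname{Var}(Y_vf(X_v))\le\kappa\bigl(\operatorname{Var}S(f)+\|f\|_\infty^2\bigr).$$

**Remark 2.1.** Independent observations with arbitrary laws satisfy (A1′) and (A2), with $\kappa=1$. If $X_v=v$, then (A2) holds when the eigenvalues of the covariance matrix of $Y$ are bounded away from zero. It also holds when the maximal correlation between disjoint groups of observations is bounded away from one [8]. For a Markov chain, this is needed only for consecutive observations [24].

For infinite classes we use the usual entropy condition.

**(A3)** *There are $A\ge1$ and $\nu>0$ such that, for every probability measure $Q$ and every $\varepsilon\in(0,1]$, the class $\mathcal F$ contains an $\varepsilon$-net in $L^2(Q)$ with at most $(A/\varepsilon)^\nu$ elements.*

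By Haussler [13], a class of sets of VC dimension $V\geq 1$ satisfies (A3) with $\nu=2V$.

**Definition 2.2.** The *discrepancy* and the *determinant bound* of $\mathcal F$ are
$$\operatorname{disc}_n(\mathcal F)=\sup_{k\le n}\ \sup_{x_1,\dots,x_k}\ \min_{\epsilon\in\{-1,1\}^k}\ \sup_{f\in\mathcal F}\Bigl|\sum_{j=1}^k\epsilon_jf(x_j)\Bigr|,$$
$$D_n(\mathcal F)=1\vee\sup_{k\le n}\ \sup_{x_1,\dots,x_k}\ \sup_{f_1,\dots,f_k\in\mathcal F}\bigl|\det(f_i(x_j))_{i,j\le k}\bigr|^{1/k}.$$

Hadamard's inequality gives $D_n(\mathcal F)\le\sqrt n$. Finally, put $\theta=5$ if the observations are independent, and $\theta=5+3d(1+2/a)$ otherwise.

## 3. Gaussian approximation

We begin with sums of random vectors. The error in any prescribed finite family of directions does not depend on the dimension. We write $|\cdot|$ for the Euclidean norm and $\preceq$ for the order of quadratic forms.

**Theorem 3.1.** *Let $\xi_v$, $v\in T$, be centred random vectors in a Euclidean space, with $|\xi_v|\le1$. Put $S=\sum_v\xi_v$ and $\Sigma=\operatorname{Cov}(S)$. Let $u_1,\dots,u_M$ lie in the unit ball, and let $L\ge2$ be an integer with $e^L\ge nM$. Assume that:*

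*(i) for some integer $g\ge0$, the mixing coefficients of $(\xi_v)$ satisfy $\alpha(I,J)\le e^{-12L^2}$ whenever $\operatorname{dist}(I,J)>g$;*

*(ii) $\sum_v\operatorname{Cov}(\xi_v)\preceq\kappa(\Sigma+\mathrm{Id})$ for some $\kappa\ge1$.*

*Let $\Delta$ be the largest number of sites of $T$ within distance $4Lg$ of one site. Then $S$ can be coupled with $G\sim\mathcal N(0,\Sigma)$ so that*
$$P\Bigl(\max_{i\le M}|\langle u_i,S-G\rangle|>C\kappa\Delta^3L^3\Bigr)\le e^{-L},$$
*where $C$ is an absolute constant.*

For independent vectors we may take $g=0$ and $\kappa=\Delta=1$. A factorization of the class then gives the main upper bound.

**Theorem 3.2.** *Assume (A1) and (A2). Let $\mathcal F$ have $M$ elements, and let $L\ge2$ be an integer with $e^L\ge nM$. There is a coupling such that*
$$P\Bigl(\sup_{f\in\mathcal F}|S(f)-G(f)|>C\kappa D_n(\mathcal F)L^\theta\Bigr)\le e^{-L}.\tag{1}$$
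*The constant $C$ depends only on $d,a,c_0$. It is absolute for independent observations.*

**Theorem 3.3.** *Assume (A1′), (A2) and (A3). For every integer $L\ge2+\log n+\nu\log(An^2)$, there is a coupling satisfying (1).*

Under (A3) with $\nu\ge2$, we have
$$D_n(\mathcal F)\le5A\,n^{1/2-1/\nu}.\tag{2}$$
This is proved in the Appendix. It turns Theorem 3.3 into an explicit rate.

**Corollary 3.1.** *Assume (A1′), (A2) and (A3) with $\nu\ge2$. For every $\lambda>0$, there is a coupling such that, with probability at least $1-n^{-\lambda}$,*
$$n^{-1/2}\sup_{f\in\mathcal F}|S(f)-G(f)|\le Cn^{-1/\nu}(\log n)^\theta.$$
*The constant depends only on $\lambda$, $d$ and the constants in the assumptions.*

For independent observations, this replaces the exponent $1/(2+5\nu)$ of [5] by $1/\nu$. Every class of sets of VC dimension $V$ has the rate $n^{-1/(2V)}(\log n)^5$, with no condition on the law or on the boundaries of the sets.

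## 4. Lower bound and optimality

In this section, $Y_v\equiv1$ and the $X_v$ are independent with a common law.

**Theorem 4.1.** *If $D_n(\mathcal F)>1$, there is a law of the observations under which every coupling satisfies*
$$P\Bigl(\sup_{f\in\mathcal F}|S(f)-G(f)|>D_n(\mathcal F)/256\Bigr)\ge\tfrac12.$$

Let $\rho_n(\mathcal F)$ be the infimum of those $r$ for which every law admits a coupling with $P(\sup_f|S(f)-G(f)|>r)<1/2$. Under (A3), Theorems 3.3 and 4.1 give
$$D_n(\mathcal F)/256\le1\vee\rho_n(\mathcal F)\le CD_n(\mathcal F)(\log n)^5.$$

Two known results relate $D_n$ to discrepancy. Lovász, Spencer and Vesztergombi [19] proved that $D_n\le1\vee2\operatorname{disc}_n$. Matoušek [22] proved that a class of $M$ functions satisfies $\operatorname{disc}_n\le CD_n\log(nM)\sqrt{\log n}$. On any $k\le n$ points, replacing $\mathcal F$ by a $1/n$-net for the uniform measure on these points changes each signed sum by at most one. We therefore obtain the following characterization.

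**Corollary 4.1.** *Under (A3), there are positive constants $c,C$, depending only on $A$ and $\nu$, such that*
$$c\,\frac{\operatorname{disc}_n(\mathcal F)}{(\log n)^{3/2}}\le1\vee\rho_n(\mathcal F)\le C\bigl(1\vee\operatorname{disc}_n(\mathcal F)\bigr)(\log n)^5.$$

**Remark 4.1.** The exponent in Corollary 3.1 is optimal for every $\nu>2$. Partition $\mathbb N$ into blocks of sizes $k=1,2,4,\dots$. Let $\mathcal F$ consist of the zero function and, on each block, the rows of a $k\times k$ Hadamard matrix multiplied by $k^{-1/\nu}$. Fewer than $2\varepsilon^{-\nu}$ of these functions have supremum norm greater than $\varepsilon$, so (A3) holds with $A=2$. On the other hand, $D_n(\mathcal F)\ge(n/2)^{1/2-1/\nu}$.

Half-spaces in $\mathbb R^p$, $p\ge2$, give a geometric example. Their discrepancy has order $n^{1/2-1/(2p)}$ [1, 21]. Their optimal distribution-free rate is thus $n^{-1/(2p)}$, up to logarithms.

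## 5. Examples

Suppose that $f(x)=\langle u_f,\varphi(x)\rangle$ in a Hilbert space. Gram's inequality gives
$$D_n(\mathcal F)\le1\vee\Bigl(\sup_f|u_f|\,\sup_x|\varphi(x)|\Bigr).\tag{3}$$
It is enough to have such a representation on each set of at most $n$ points.

### 5.1. Partial sums of random fields

Consider boxes in $\mathbb R^p$ and $k\le n$ points, whose coordinates may be replaced by their ranks. An initial segment of $\{1,\dots,k\}$ is a disjoint union of at most $1+\log_2k$ dyadic intervals of length at most $k$. Each point lies in at most $1+\log_2k$ such intervals. Since a box is a signed sum of $2^p$ orthants, (3) gives $D_n\le(2+2\log_2n)^p$.

We apply Theorem 3.2 with $X_v=v$. A class of VC dimension $V$ has at most $(n+1)^V$ traces on $T$, so only $\alpha$-mixing is needed.

**Corollary 5.1.** *Let $Y$ be a centred field with $|Y_v|\le1$ that satisfies (A1), and let the eigenvalues of its covariance matrix be at least $1/\kappa$. For every $\lambda>0$, it can be coupled with a Gaussian field $Y^*$ with the same mean and covariance so that, with probability at least $1-n^{-\lambda}$,*
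$$\max_{B\text{ a box}}\Bigl|\sum_{v\in B\cap T}(Y_v-Y^*_v)\Bigr|\le C(\log n)^{\theta+d}.$$
*If boxes are replaced by any class of VC dimension $V\ge1$, the same holds with the bound $Cn^{1/2-1/(2V)}(\log n)^\theta$.*

No stationarity, Markov property or representation by independent innovations is required. In particular, the covariance may be periodic or almost periodic.

### 5.2. Kernel density estimation

Let $f_z(x)=\exp\{-|x-z|^2/(2h^2)\}$ on $\mathbb R^p$, with $z\in\mathbb Q^p$. This is a VC-subgraph class, so (A3) holds with constants depending only on $p$ [30, Section 2.6]. The kernel is positive definite, and (3) gives $D_n=1$. The small discrepancy of such kernels was observed by Phillips and Tai [25].

Let $\hat f_h$ be the Gaussian kernel density estimator based on independent observations. By Theorem 3.3 and continuity, with probability at least $1-n^{-\lambda}$ the process $\sqrt{nh^p}(\hat f_h-E\hat f_h)$ is within
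$$C(\log n)^5(nh^p)^{-1/2}$$
of its Gaussian counterpart, uniformly on $\mathbb R^p$. This holds for every law, bandwidth and dimension. For $p\ge3$, the exponent $1/2$ improves on the exponents $1/(2p)$ and $1/p$ obtained for kernel estimators in [27] and [9].

## 6. Conclusions and open problems

Up to logarithmic factors, the distribution-free error of strong approximation over a bounded class of VC type equals its discrepancy. The same upper bound holds for non-stationary mixing fields that satisfy (A2).

We have not tried to optimize the powers of the logarithm. The law in Theorem 4.1 depends on $n$, and a fixed law may admit a better rate. For dependent observations, we do not know how far (A2) can be weakened, or what the optimal rates are under polynomial mixing.

## Appendix

Tensors carry the Hilbert–Schmidt inner product and norm. Let $\gamma$ be a standard normal vector in $\mathbb R^m$ with density $\phi$, and let $H_l=(-1)^l\nabla^l\phi/\phi$ be the Hermite tensor of order $l$. We use three standard facts.

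* For bounded real variables measurable with respect to $\mathcal A_I$ and $\mathcal A_J$,
$$|\operatorname{cov}(U,U')|\le4\alpha(I,J)\|U\|_\infty\|U'\|_\infty.\tag{4}$$
* For a deterministic tensor $\Theta$ of order $l$ and $q\ge2$, hypercontractivity [14, Theorem 5.10] gives
$$\|\langle\Theta,H_l(\gamma)\rangle\|_q\le(q^l\,l!)^{1/2}|\Theta|.\tag{5}$$
* Strassen's theorem [28]: if two random elements of a Polish metric space satisfy $P(Z\in B)\le P(\operatorname{dist}(Z',B)\le r)+\delta$ for every closed set $B$, they can be coupled so that $P(\operatorname{dist}(Z,Z')>r)\le\delta$.

Couplings with a common marginal are glued by conditional distributions. For a smooth function $F$ on $\mathbb R^m$, put
$$|F|_k=\sup_z\ \sup_{|a_1|,\dots,|a_k|\le1}|\langle a_1\otimes\dots\otimes a_k,\nabla^kF(z)\rangle|.$$
We first prove three lemmas.

**Lemma A.1.** *Let $\xi_v\in\mathbb R^m$ be centred, with $|\xi_v|\le1$, and suppose that $\alpha(I,J)\le\alpha_0$ whenever $\operatorname{dist}(I,J)>g$. Let $K\ge4$, and suppose that at most $\Delta$ sites lie within distance $Kg$ of any site. Put $S=\sum_v\xi_v$, $\Sigma=\operatorname{Cov}(S)$ and $\Gamma=\sum_v\operatorname{Cov}(\xi_v)$.*

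*There are index sets $\mathcal I_k$ with $|\mathcal I_k|\le4^k$, numbers $|c_\tau|\le1$, and random vectors $\eta_i^{v,\tau}$ satisfying*
$$|\eta_i^{v,\tau}|\le\Delta,\qquad\sum_vE\bigl[\eta_i^{v,\tau}\otimes\eta_i^{v,\tau}\bigr]\preceq\Delta^2\Gamma,\tag{6}$$
*such that, for every smooth $F$ with bounded derivatives of orders $1,\dots,K$,*
$$E\langle S,\nabla F(S)\rangle-E\langle\Sigma,\nabla^2F(S)\rangle=\sum_{k=3}^{K-1}\sum_{\tau\in\mathcal I_k}c_\tau\sum_v\bigl\langle E[\eta_1^{v,\tau}\otimes\dots\otimes\eta_k^{v,\tau}],E\nabla^kF(S)\bigr\rangle+R,$$
*where*
$$|R|\le n(4\Delta)^K|F|_K+8\alpha_0n^2(4m\Delta)^K\max_{1\le k\le K}|F|_k.$$

**Proof.** Fix $v$. Let $B_j$ be the set of sites within distance $jg$ of $v$, and put $U_j=\sum_{w\in B_j}\xi_w$. Thus $U_0=\xi_v$.

Let $\Omega$ be a bounded random tensor of order $k<K$ that depends only on the sites in $B_j$. Put $\Omega^\circ=\Omega-E\Omega$. Taylor's formula for $\nabla^kF(S-U_{j+1})$ about $S$ gives
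$$\begin{aligned}E\langle\Omega,\nabla^kF(S)\rangle={}&\langle E\Omega,E\nabla^kF(S)\rangle+\sum_{l=1}^{K-k-1}\frac{(-1)^{l+1}}{l!}E\langle\Omega^\circ\otimes U_{j+1}^{\otimes l},\nabla^{k+l}F(S)\rangle\\&+E\langle\Omega^\circ,\nabla^kF(S-U_{j+1})\rangle+R_\Omega.\end{aligned}\tag{7}$$
Here $R_\Omega$ is the integral remainder. It pairs $\Omega^\circ\otimes U_{j+1}^{\otimes(K-k)}$ with values of $\nabla^KF$, with total weight at most one.

Start with $\Omega=\xi_v$ and $j=0$, and apply (7) again to every term of the sum over $l$. The order increases at each step, so the procedure stops. The tensors of order $k\ge2$ that occur are indexed by the $2^{k-2}$ compositions of $k-1$. A composition with $j$ parts gives a tensor that depends only on $B_j$.

Call a tensor *elementary* if it has the form $E[\eta_1\otimes\dots\otimes\eta_k\mid\xi]$, where each $\eta_i$ is one of $U_0,\dots,U_K$, computed from the field $\xi$ or from an independent copy of it. The expectation of an elementary tensor is elementary, as we see by replacing $\xi$ with a fresh copy. Centring therefore at most doubles the number of elementary terms. Hence each $\Omega$ of order $k$ is a signed sum of at most $2^{k-1}$ elementary tensors, and each $\Omega^\circ$ is a signed sum of at most $2^k$.

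The first terms on the right of (7) with $k\ge3$ now give the stated sum. Its labels and coefficients do not depend on $v$. The first bound in (6) is clear. For the second, use
$$\langle u,U_j\rangle^2\le\Delta\sum_{w\in B_j}\langle u,\xi_w\rangle^2$$
and sum over $v$.

The term of order one is zero. The term of order two has the coefficient $E[\xi_v\otimes U_1]$. By (4), the sum of these coefficients over $v$ differs from $\Sigma$ by at most $4\alpha_0n^2$ in each entry. This contributes at most $4\alpha_0n^2m^2|F|_2$ to $R$.

For fixed $v$, all the tensors $\Omega^\circ$ together contain at most $4^K$ elementary terms. The terms $R_\Omega$ therefore contribute at most $(4\Delta)^K|F|_K$. Finally, $S-U_{j+1}$ depends only on sites at distance greater than $g$ from $B_j$. Applying (4) to each of the $m^k$ coordinates bounds the remaining terms of (7) by $4\alpha_0(4m\Delta)^K\max_k|F|_k$ in total. Summing over $v$ proves the lemma. ∎

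**Lemma A.2.** *Let $\mathcal F$ have $M$ elements, put $D=D_n(\mathcal F)$, and let $L\ge2$ satisfy $e^L\ge nM$. For every probability measure $Q$ on $\mathcal X$, there are a measurable map $\varphi$ into a Euclidean space and decompositions*
$$f=\langle u_f,\varphi\rangle+r_f,\qquad f\in\mathcal F,$$
*with $|u_f|\le1$, $\sup_x|\varphi(x)|\le CDL^2$ and $n\int r_f^2\,dQ\le CD^2$. The constant $C$ is absolute.*

**Proof.** *Step 1.* Give $\mathcal F$ the uniform probability measure. Write the singular value decomposition of the kernel $(f,x)\mapsto f(x)$ as $\sum_i\sigma_ia_i(f)b_i(x)$. Here $\sigma_1\ge\sigma_2\ge\dots$, the $a_i$ are orthonormal on $\mathcal F$, and the $b_i$ are orthonormal in $L^2(Q)$.

For $k\le n$, draw $f_1,\dots,f_k$ and $x_1,\dots,x_k$ independently from these two measures. The Cauchy–Binet formula and orthonormality give
$$D^{2k}\ge E\det(f_i(x_j))^2=(k!)^2\sum_{i_1<\dots<i_k}\sigma_{i_1}^2\cdots\sigma_{i_k}^2\ge k!\Bigl(\sum_{i\ge k}\sigma_i^2\Bigr)^k.$$
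For the last inequality, choose distinct indices one at a time, noting that at most $k-1$ indices are excluded at each choice. Since $k!\ge(k/e)^k$,
$$\sum_{i\ge k}\sigma_i^2\le eD^2/k,\qquad k\le n.$$
The Cauchy–Schwarz inequality on dyadic ranges of indices then gives $\sum_{i\le n}\sigma_i\le CDL$.

Put $u_f=(\sqrt{\sigma_i}\,a_i(f))_{i\le n}$ and $\psi=(\sqrt{\sigma_i}\,b_i)_{i\le n}$. Both $\int|\psi|^2dQ$ and the average of $|u_f|^2$ are at most $CDL$. The average of $\int(f-\langle u_f,\psi\rangle)^2dQ$ is at most $eD^2/n$. By Markov's inequality, at least half of the functions satisfy
$$|u_f|^2\le CDL,\qquad\int(f-\langle u_f,\psi\rangle)^2dQ\le4eD^2/n.\tag{8}$$
Repeat the construction with the remaining functions. At most $1+\log_2M$ rounds are needed. Concatenate the maps $\psi$ and pad the vectors $u_f$ with zeros. Then (8) holds for every $f$, and $\int|\psi|^2dQ\le CDL^2$.

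*Step 2.* We now make the map uniformly bounded. Put $B_0=\mathcal X$. For $l=1,\dots,\lceil\log_2n\rceil$, apply Step 1 to $Q(\cdot\mid B_{l-1})$, obtaining $u_f^l$ and $\psi^l$. We stop earlier if $Q(B_{l-1})=0$.

Let $E_l$ be the subset of $B_{l-1}$ on which $|\psi^l|^2$ is at most twice its conditional mean, and put $B_l=B_{l-1}\setminus E_l$. Then $Q(B_l)\le2^{-l}$.

Take $u_f=(u_f^l)_l$ and $\varphi=(\psi^l1_{E_l})_l$. Both $|u_f|^2$ and $|\varphi|^2$ are at most $CDL^2$. On the last set $B_l$, whose measure is at most $1/n$, we have $r_f=f$. Hence
$$n\int r_f^2\,dQ\le4eD^2\sum_lQ(B_{l-1})+1\le CD^2.$$
Rescaling $u_f$ and $\varphi$ completes the proof. ∎

**Lemma A.3.** *Let $X_1,\dots,X_k$, $k\le n$, be independent. Let $\mathcal H$ be a countable class of functions with values in $[0,1]$ such that $\sum_iEh(X_i)\le1$ for all $h\in\mathcal H$. Suppose that, for every $Q$, it contains a $(2n)^{-1}$-net in $L^2(Q)$ of size at most $H$. Then, for $z>1$,*
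$$P\Bigl(\sup_{h\in\mathcal H}\sum_ih(X_i)>z\Bigr)\le2He^{3-(z-1)/4}.$$

**Proof.** We use the classical double-sample argument. Let $(X_i')$ be an independent copy of the sample. By Markov's inequality, the probability in question is at most twice the probability that some $h$ satisfies $\sum h(X_i)>z$ and $\sum h(X_i')\le2$.

Fix the $2k$ points and a net for their uniform measure. On the latter event, some member $h$ of the net satisfies $\sum h(X_i)>z-1$ and $\sum h(X_i')\le3$. Exchange the two points of each pair independently with probability $1/2$. Since $e^{-x}\le1-x/2$ on $[0,1]$, the mean of $\exp\{-\sum h(X_i')\}$ over these exchanges is at most
$$\exp\Bigl\{-\tfrac14\sum_i\bigl(h(X_i)+h(X_i')\bigr)\Bigr\}.$$
Markov's inequality and a union bound over the net give the result. ∎

**Proof of Theorem 3.1.** Project onto the span of the $u_i$. This preserves the assumptions, and the projected Gaussian vector can be extended at the end. We may thus work in dimension $m\le M$, where $\|z\|_*=\max_i|\langle u_i,z\rangle|$ is a norm and $\|z\|_*\le|z|$.

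*Step 1: interpolation.* Put $K=4L$ and $N=16\Delta K$. For $t\in[0,1]$, let
$$s=\sqrt{1-t},\qquad\Lambda_t=t\Sigma+N^2\mathrm{Id},\qquad Z_t=sS+\Lambda_t^{1/2}\gamma,$$
where $\gamma$ is independent of $S$.

Let $h$ be bounded, with Euclidean Lipschitz constant at most one. Put $F(z)=Eh(sz+\Lambda_t^{1/2}\gamma)$. We may place one derivative on $h$ and the others on the Gaussian density. Thus, for *any* $i\le k$,
$$\langle a_1\otimes\dots\otimes a_k,\nabla^kF(z)\rangle=s^kE\Bigl[\langle a_i,\nabla h(sz+\Lambda_t^{1/2}\gamma)\rangle\Bigl\langle\bigotimes_{l\ne i}\Lambda_t^{-1/2}a_l,H_{k-1}(\gamma)\Bigr\rangle\Bigr].\tag{9}$$
Since $\|\langle\Theta,H_l(\gamma)\rangle\|_2\le\sqrt{l!}\,|\Theta|$, it follows that $|F|_k\le s(\sqrt K/N)^{k-1}$ for $1\le k\le K$.

For $0<t<1$, the heat equation gives
$$\frac d{dt}Eh(Z_t)=-\frac1{2s^2}\Bigl(E\langle S,\nabla F(S)\rangle-E\langle\Sigma,\nabla^2F(S)\rangle\Bigr).\tag{10}$$
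Apply Lemma A.1 with $\alpha_0=e^{-12L^2}$. We have $\Delta\le n$ and $4m\Delta\le e^{2L}$, so its remainder satisfies
$$|R|\le s\Bigl(4n^2(4\sqrt K)^{1-K}+8e^{-12L^2+2L+8L^2}\Bigr)\le2se^{-2L}.$$

*Step 2: the velocity.* Let $\Pi_j$, $j\ge0$, be the spectral projection of $\Sigma+\mathrm{Id}$ for the interval $[2^j,2^{j+1})$. The spectrum lies in $[1,n^2+1]$, so at most $4L$ of these projections are non-zero. Write $\Pi_{>j}$ and $\Pi_{\ge j}$ for the corresponding sums.

Expand a tensor product in these bands. Group the terms according to the lowest band $j$ that occurs and the first position $i$ at which it occurs. This gives
$$\eta_1\otimes\dots\otimes\eta_k=\sum_j\sum_{i=1}^k\Bigl(\bigotimes_{l<i}\Pi_{>j}\eta_l\Bigr)\otimes\Pi_j\eta_i\otimes\Bigl(\bigotimes_{l>i}\Pi_{\ge j}\eta_l\Bigr).$$
Insert this identity into Lemma A.1, and use (9) with this choice of $i$.

For fixed $k,\tau,j,i$, denote by $\zeta_1^v,\dots,\zeta_{k-1}^v$ the vectors
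$$\Lambda_t^{-1/2}\Pi_{>j}\eta_l^{v,\tau}\quad(l<i),\qquad\Lambda_t^{-1/2}\Pi_{\ge j}\eta_l^{v,\tau}\quad(l>i).$$
Then (10) becomes
$$\frac d{dt}Eh(Z_t)=E\langle\nabla h(Z_t),W_t\rangle+R_t,\qquad|R_t|\le e^{-2L}/s,\tag{11}$$
where
$$W_t=-\frac12\sum_{k=3}^{K-1}s^{k-2}\sum_{\tau\in\mathcal I_k}c_\tau\sum_{j,i}\sum_vE_\eta\Bigl[\Pi_j\eta_i^{v,\tau}\,\langle\zeta_1^v\otimes\dots\otimes\zeta_{k-1}^v,H_{k-1}(\gamma)\rangle\Bigr].$$
The expectation $E_\eta$ is taken with $\gamma$ fixed. The random vector $W_t$ does not depend on $h$.

*Step 3: the size of the velocity.* Fix $|u|\le1$. Apart from a factor of modulus at most one, the term of $\langle u,W_t\rangle$ indexed by $k,\tau,j,i$ is $\langle\Theta,H_{k-1}(\gamma)\rangle$, where
$$\Theta=\sum_vE\bigl[\langle\Pi_ju,\eta_i^{v,\tau}\rangle\,\zeta_1^v\otimes\dots\otimes\zeta_{k-1}^v\bigr].$$
The projections commute with $\Lambda_t$, and $\Lambda_t$ dominates both $t(\Sigma+\mathrm{Id})$ and $N^2\mathrm{Id}$. Hence (6) and assumption (ii) give
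$$\sum_vE\langle\Pi_ju,\eta_i^{v,\tau}\rangle^2\le\kappa\Delta^22^{j+1},\qquad\sum_vE[\zeta_1^v\otimes\zeta_1^v]\preceq\frac{\kappa\Delta^2}t\,\mathrm{Id},$$
and
$$|\zeta_l^v|\le\varepsilon_j:=\frac\Delta{\max\{N,(t2^j)^{1/2}\}}.$$

Let $\Xi$ be a tensor of order $k-1$ and norm one, regarded as a linear map in its first argument. Then
$$\sum_vE\langle\Xi,\zeta_1^v\otimes\dots\otimes\zeta_{k-1}^v\rangle^2\le\varepsilon_j^{2(k-2)}\sum_vE|\Xi\zeta_1^v|^2\le\varepsilon_j^{2(k-2)}\kappa\Delta^2/t.$$
The Cauchy–Schwarz inequality, followed by the supremum over $\Xi$, yields
$$|\Theta|\le\sqrt2\,\kappa\Delta^2(2^j/t)^{1/2}\varepsilon_j^{k-2}\le\sqrt2\,\kappa\Delta^3(16K)^{3-k}\omega(t),\qquad\omega(t):=\min\{t^{-1},nt^{-1/2}\}.$$
In the second inequality, one factor $\varepsilon_j$ absorbs $2^{j/2}$; we also used $2^{j/2}\le nN$. Each of the other $k-3$ factors is at most $\Delta/N=(16K)^{-1}$.

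Apply (5) with $q=K$, noting that $(K^{k-1}(k-1)!)^{1/2}\le\sqrt2K^{k-2}$. Summing over $k,\tau,j,i$ gives
$$\|\langle u,W_t\rangle\|_K\le C\kappa\Delta^3LK\,\omega(t)\sum_{k\ge3}k\,4^k16^{3-k}\le C\kappa\Delta^3L^2\omega(t).$$
Since $M^{1/K}\le2$, there is $b=C\kappa\Delta^3L^2\ge1$ such that
$$\bigl(E\|W_t\|_*^K\bigr)^{1/K}\le b\,\omega(t),\qquad\int_0^1\omega(t)\,dt=2+2\log n\le3L.\tag{12}$$

*Step 4: the coupling.* Fix a non-empty closed set $B$, and let $d_B$ be the distance to $B$ in the norm $\|\cdot\|_*$. Almost everywhere, $|\langle\nabla d_B,z\rangle|\le\|z\|_*$ for all $z$.

Choose a smooth non-increasing function $\chi$ that equals one on $(-\infty,0]$, vanishes on $[2b,\infty)$, and satisfies $|\chi'|\le1/b$. Put
$$r(t)=e^2b\int_0^t\omega(x)\,dx,\qquad\Phi(t)=E\chi\bigl(d_B(Z_t)-r(t)\bigr).$$
The function $\Phi$ is continuous on $[0,1]$ and continuously differentiable on $(0,1)$. By (11), the sign of $\chi'$ and (12),
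$$\Phi'(t)\ge-\frac1bE\bigl(\|W_t\|_*-e^2b\,\omega(t)\bigr)_+-\frac{e^{-2L}}s\ge-\omega(t)e^{-2(K-1)}-\frac{e^{-2L}}s.$$
Integration gives
$$P(Z_0\in B)\le\Phi(0)\le\Phi(1)+3e^{-2L}\le P\bigl(d_B(Z_1)\le r(1)+2b\bigr)+3e^{-2L}.$$
By Strassen's theorem, the laws of $Z_0$ and $Z_1$ can be coupled so that $\|Z_0-Z_1\|_*\le CbL$ outside an event of probability $3e^{-2L}$.

Now $Z_0=S+N\gamma$, and $Z_1$ has the law of $G+N\gamma'$, with $\gamma'$ standard normal and independent of $G$. Glue these two representations to the coupling. We have $P(\|\gamma\|_*>3\sqrt L)\le2Me^{-9L/2}\le e^{-2L}$, and likewise for $\gamma'$. Therefore
$$\|S-G\|_*\le CbL+6N\sqrt L\le C\kappa\Delta^3L^3$$
outside an event of probability $5e^{-2L}\le e^{-L}$. ∎

**Proof of Theorem 3.2.** We use Theorem 3.1 with $3L$ in place of $L$. By (A1), its condition (i) holds with $g\le CL^{2/a}$, so that $\Delta\le CL^{d(1+2/a)}$. For independent observations, $g=0$ and $\Delta=1$.

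Let $Q$ be the average of the laws of the $X_v$, and apply Lemma A.2. Write $\bar D=CD_n(\mathcal F)L^2\ge1$ for its bound on $|\varphi|$. The vectors
$$\xi_v=\frac{Y_v\varphi(X_v)-E[Y_v\varphi(X_v)]}{2\bar D}$$
have norm at most one. Condition (ii) follows by applying (A2) to the functions $\langle u,\varphi\rangle/(2\bar D)$. Hence we can construct the Gaussian vector $G(\varphi)$ so that
$$\max_f|\langle u_f,S(\varphi)-G(\varphi)\rangle|\le C\kappa\bar D\Delta^3L^3$$
outside an event of probability $e^{-3L}$. Extend it to a Gaussian vector $(G(\varphi),(G(r_f))_f)$ with the covariance of $(S(\varphi),(S(r_f))_f)$. Put $G(f)=\langle u_f,G(\varphi)\rangle+G(r_f)$.

It remains to bound the remainders, for which $\|r_f\|_\infty\le2\bar D$. Use the Cauchy–Schwarz inequality for pairs of sites within distance $g$, and (4) for all other pairs. This gives
$$\operatorname{Var}S(r_f)\le\Delta n\int r_f^2\,dQ+16n^2\bar D^2e^{-108L^2}\le C\Delta\bar D^2.$$
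Thus $|G(r_f)|\le C\bar D\sqrt{\Delta L}$ outside an event of probability $e^{-3L}$.

Theorem 3.1 in dimension one, applied to $S(r_f)/(4\bar D)$, transfers this Gaussian tail bound to $S(r_f)$:
$$P\bigl(|S(r_f)|>C\kappa\bar D\Delta^3L^3\bigr)\le2e^{-3L}.$$
This inequality concerns only the law of $S(r_f)$, so it holds in the coupling already constructed. The total exceptional probability is at most $(1+3M)e^{-3L}\le e^{-L}$. Finally, $\bar D\Delta^3L^3\le CD_n(\mathcal F)L^\theta$. ∎

**Proof of Theorem 3.3.** Let $Q$ be as in the preceding proof. Choose an $n^{-2}$-net $\mathcal F_0\subset\mathcal F$ in $L^2(Q)$, of size $M\le(An^2)^\nu$, and let $\pi f$ be an element of the net nearest to $f$. Apply Theorem 3.2 to $\mathcal F_0$ with $2L$ in place of $L$, and extend $G$ to $\mathcal F$. We must bound $S$ and $G$ on the class $\mathcal R=\{f-\pi f:f\in\mathcal F\}$. For every probability measure, this class contains an $\varepsilon$-net of size at most $M(2A/\varepsilon)^\nu$.

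For every bounded $h$, we have $\operatorname{Var}G(h)\le n^2\int h^2dQ$. Dudley's entropy bound [30, Corollary 2.2.8] therefore gives
$$E\sup_{h\in\mathcal R}|G(h)|\le C\int_0^{2/n}\bigl(\log M+\nu\log(2An/x)\bigr)^{1/2}dx\le C\sqrt L.$$
The variances are at most one. By Gaussian concentration, the supremum is at most $C\sqrt L$ outside an event of probability $e^{-2L}$.

For $h\in\mathcal R$, we have $\sum_vE|h(X_v)|\le1$, and so
$$|S(h)|\le1+\sum_v|h(X_v)|.$$
Choose $g\le CL^{2/a}$ so that $\beta(I,J)\le e^{-3L}$ when $\operatorname{dist}(I,J)>g$; take $g=0$ for independent observations. Split $T$ into its at most $\min\{n,(g+1)^d\}$ residue classes modulo $g+1$. By induction on $k$, the joint law on a class of $k$ sites is within total variation distance $ke^{-3L}$ of the product of its marginals.

Apply Lemma A.3 on each class, with
$$\mathcal H=\{|h|/2:h\in\mathcal R\},\qquad H=M(4An)^\nu\le e^{3L},\qquad z=CL.$$
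For large $C$, this gives $\sup_{\mathcal R}|S(h)|\le C(g+1)^dL\le CL^\theta$ outside an event of probability $2e^{-2L}$. The total exceptional probability is at most $4e^{-2L}\le e^{-L}$. ∎

**Proof of (2).** Fix a non-singular matrix $(f_i(x_j))_{i,j\le k}$, and let $Q$ be uniform on $x_1,\dots,x_k$. Order the functions so that each is farthest, in $L^2(Q)$, from the set of its predecessors among the functions that remain. Let $\delta_i$ be this distance for $f_i$, $i\ge2$.

The functions $f_1,\dots,f_i$ are $\delta_i$-separated. By (A3), $i\le(3A/\delta_i)^\nu$, that is, $\delta_i\le3Ai^{-1/\nu}$. Subtract from each row after the first its nearest predecessor in the original matrix. This does not change the determinant. Hadamard's inequality now gives
$$|\det(f_i(x_j))|^{1/k}\le3A\sqrt k\,(k!)^{-1/(\nu k)}\le3e^{1/\nu}Ak^{1/2-1/\nu}\le5An^{1/2-1/\nu}.\qquad∎$$

**Proof of Theorem 4.1.** Choose a matrix $(f_i(x_j))_{i,j\le k}$, $k\le n$, for which $D_0=|\det(f_i(x_j))|^{1/k}$ exceeds both $1$ and $D_n(\mathcal F)/2$. Then $l=k-1\ge1$.

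Subtract the last column from the others and expand along the last column. After relabelling the functions, the matrix $B=(f_i(x_j)-f_i(x_k))_{i,j\le l}$ satisfies
$$|\det B|\ge D_0^k/k\ge(D_0/2)^l.$$

Give mass $1/(2n)$ to each of $x_1,\dots,x_l$, and the remaining mass to $x_k$. Let $Z\in\mathbb Z_+^l$ count the observations at $x_1,\dots,x_l$. Then $(S(f_i))_{i\le l}=B(Z-EZ)$, and
$$\operatorname{Cov}(Z)=\tfrac12\mathrm{Id}-\tfrac1{4n}\mathbf 1\mathbf 1^{\mathrm T}\succeq\tfrac14\mathrm{Id}.$$
The density of $(G(f_i))_{i\le l}$ is consequently at most $1/|\det B|$.

By Markov's inequality, $\sum_jZ_j\le2l$ with probability at least $3/4$. On this event, $Z$ takes at most $\binom{3l}l\le8^l$ values. If the coupling error is also at most $r$, the Gaussian vector lies in a fixed union of at most $8^l$ cubes of side $2r$. Hence, under every coupling,
$$P\Bigl(\sup_f|S(f)-G(f)|\le r\Bigr)\le\frac14+\frac{8^l(2r)^l}{|\det B|}\le\frac14+\Bigl(\frac{32r}{D_0}\Bigr)^l.$$
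For $r=D_n(\mathcal F)/256$, the right-hand side is at most $1/2$. ∎
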